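# The Higgs algebra of a curve of arbitrary genus: semicanonical basis and presentation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pouchin identified the Higgs algebra of $\mathbb P^1$ and proved that it has a unique semicanonical basis. We prove existence and uniqueness of the semicanonical basis for every smooth projective complex curve, over $\mathbb Z$. We identify the Higgs algebra with the algebra of all constructible functions on the stack of coherent sheaves that have nilpotent characteristic cycle. In every genus $g\ge1$ we give a presentation by explicit quadratic relations.

## 1. Introduction

Let $X$ be a smooth connected projective complex curve of genus $g$, with canonical bundle $K$ of degree $\ell=2g-2$. The class of a coherent sheaf $F$ is $[F]=(\operatorname{rk}F,\deg F)$. We order $\mathbb Z^2$ lexicographically, so the classes of sheaves are exactly the $\alpha\ge0$. Let $\mathrm{Coh}_\alpha$ be the smooth irreducible stack of sheaves of class $\alpha$. The global nilpotent cone $\Lambda_\alpha\subset T^*\mathrm{Coh}_\alpha$ is the stack of Higgs sheaves $M=(F,\theta)$ with $\theta:F\to F\otimes K$ nilpotent.

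Call an open substack *bounded* if it is of finite type. Consider the $\mathbb Z$-valued functions on $\Lambda_\alpha$ that are constructible on every bounded open substack. They form a complete topological group, in which $f_n\to0$ if $f_n$ is eventually zero on each bounded open substack. Integration with respect to the Euler characteristic defines an associative product
$$(ff')(M)=\int_{M'\subset M}f(M/M')\,f'(M')\,d\chi .$$
It is continuous, because the subobjects and quotients of fixed class of a bounded family form bounded families.

Let $e_\alpha$ be the characteristic function of the zero section $\{\theta=0\}\subset\Lambda_\alpha$, so $e_0=1$. Let $\mathcal H^0=\bigoplus_\alpha\mathcal H^0_\alpha$ be the ring generated by the $e_\alpha$. The **Higgs algebra** is $\mathcal H=\bigoplus_\alpha\mathcal H_\alpha$, where $\mathcal H_\alpha$ is the closure of $\mathcal H^0_\alpha$. For an irreducible component $Z$ of $\Lambda_\alpha$, let $\rho_Z(f)$ be the generic value of $f$ on $Z$.

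### Previous results

Semicanonical bases were introduced for quivers by Lusztig [Lu]. Pouchin [P] treated $X=\mathbb P^1$, over a field of characteristic zero and with generators of rank at most one. He identified the algebra with a completion of $U^+(\widehat{\mathfrak{sl}}_2)$ and proved that it has a unique basis dual to the $\rho_Z$. Schiffmann's lectures [S1] record the case of arbitrary curves as an open problem.

The closest later results are the following.

- Bozec [B], using [S2, MS], classified the components of $\Lambda_\alpha$ in every genus.
- Sala and Schiffmann [SS] proved that the zero sections generate the cohomological Hall algebra of $\Lambda$ over the ring of tautological classes.
- Hennecart [H] proved for $g=1$ that characteristic cycles identify the completed Grothendieck group of spherical Eisenstein sheaves with the group of Lagrangian cycles on $\Lambda$.
- Neguţ, Sala and Schiffmann [NSS] gave a presentation of the generic spherical Hall algebra of curves over finite fields.
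- Yuan [Y] constructed the canonical basis of the spherical Hall algebra in every genus. Subject to a conjecture, he extended the characteristic cycle isomorphism to every genus.

These results concern homology, perverse sheaves or point counts. They do not determine the convolution algebra of functions on $\Lambda$. To my knowledge, neither its structure nor its semicanonical basis was known for any curve of positive genus.

### New results

**Theorem A.** *For every $X$ and $\alpha$, the map*
$$(\rho_Z)_Z:\ \mathcal H_\alpha\longrightarrow\prod_{Z\in\operatorname{Irr}\Lambda_\alpha}\mathbb Z$$
*is an isomorphism of topological groups. Thus there is a unique $b_Z\in\mathcal H_\alpha$ that is generically $1$ on $Z$ and generically $0$ on every other component. The family $(b_Z)$ is locally finite, and every $f\in\mathcal H_\alpha$ equals $\sum_Z\rho_Z(f)b_Z$.*

In particular, the $b_Z$ have integer values and integer structure constants.

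Let $\mathcal N_\alpha$ be the group of $\mathbb Z$-valued functions on $\mathrm{Coh}_\alpha$ that are constructible on bounded open substacks and have characteristic cycle supported on $\Lambda_\alpha$.

**Theorem B.** *For every $X$, restriction to $\theta=0$ is an isomorphism of graded topological rings from $\mathcal H$ onto $\bigoplus_\alpha\mathcal N_\alpha$ with its Hall product.*

Put $E_a(x)=\sum_d e_{(a,d)}x^d$, where $e_{(0,0)}=1$ and $e_{(0,d)}=0$ for $d<0$. Put $\tau(r,d)=(r,d+\ell r)$.

**Theorem C.** *Let $g\ge1$. The ring $\mathcal H^0$ is presented by the generators $e_\alpha$, $\alpha>0$, and the coefficients of the relations*
$$E_b(y)E_a(x)=\Big(\frac yx\Big)^{b\ell}\Big(1-\frac yx\Big)^{(a-b)\ell}E_a(x)E_b(y),\qquad a\ge b\ge0.\tag{R}$$
*The monomials $e_{v_1}\cdots e_{v_s}$ with all $v_k>0$ and $v_k\ge\tau v_{k+1}$ form a $\mathbb Z$-basis of $\mathcal H^0$. Those of class $\alpha$ form a locally finite family, and each element of $\mathcal H_\alpha$ is uniquely a possibly infinite integer combination of them.*

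For an elliptic curve, $\mathcal H$ is therefore a completed polynomial ring.

All proofs work equally over $\mathbb Q$. For $g=0$, Pouchin's existence theorem and Theorem A show that our algebra over $\mathbb Q$ is his. For $g\ge1$ the generators of higher rank are indispensable (Corollary 5.3). We do not treat weighted curves or the loop crystals of [P].

The main difficulty is uniqueness: an element of $\mathcal H$ must be determined at every point by its generic values. For products of two generators we deduce this from a characteristic cycle computation (§3). This gives an exchange rule for adjacent letters of a monomial, which, together with a finiteness argument, handles all products (§4). The relations (R) come from a duality for Quot schemes (§5).

The choice of generators and the triangularity with respect to Jordan types follow [SS]. The use of evaluation functionals follows [GLS].

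## 2. Words and Jordan strata

The Euler form is $\langle(r,d),(r',d')\rangle=(1-g)rr'+rd'-r'd$. The map $\tau$ preserves the order, and
$$\langle\alpha,\tau\beta\rangle=-\langle\beta,\alpha\rangle.\tag{1}$$
Write $\mathrm{Gr}_\gamma(F)$ for the Quot scheme of subsheaves of $F$ of class $\gamma$.

A *word* of class $\alpha$ is a sequence $w=(w_1,\dots,w_s)$ of classes $w_k\ge0$ with sum $\alpha$. We set $w_k=0$ for $k>s$ and ignore trailing zeros. Put
$$m_w=e_{w_1}\cdots e_{w_s},\qquad w_{>k}=\sum_{j>k}w_j,\qquad p(w)=\sum_k(\operatorname{rk}w_k)^2 .$$
Then $m_w(M)=\chi(\mathrm{Fl}_w(M))$, where $\mathrm{Fl}_w(M)$ is the projective scheme of *flags of type $w$*:
$$F=F^0\supset\dots\supset F^s=0,\qquad [F^{k-1}/F^k]=w_k,\qquad\theta F^{k-1}\subset F^k\otimes K .$$
By properness, admitting a flag of type $w$ is a closed condition on $M$.

Let $R^k=(\operatorname{im}\theta^k)\otimes K^{-k}\subset F$. The *Jordan type* of $M$ is the word $v$ with $v_k=[R^{k-1}/R^k]$. Since $\theta$ maps $R^{k-1}/R^k$ onto $(R^k/R^{k+1})\otimes K$, we have $v_k\ge\tau v_{k+1}$ for all $k$. Words satisfying these inequalities are called **standard**. Let $S_v\subset\Lambda_\alpha$ be the reduced locally closed substack of Higgs sheaves of Jordan type $v$.

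We use the following known result, valid in every genus. See [B, §2.2], which builds on [La1, La2, S2, MS].

> *The cone $\Lambda_\alpha$ is Lagrangian. For each standard word $v$ of class $\alpha$, the stack $S_v$ is nonempty and irreducible. The closures $Z_v=\overline{S_v}$ are exactly the irreducible components of $\Lambda_\alpha$.*

Bozec labels $S_v$ by the classes $\tau^{k-1}v_k-\tau^kv_{k+1}$. We write $\rho_v=\rho_{Z_v}$.

**Lemma 2.1.** *Let $M\in S_v$. Then $\mathrm{Fl}_v(M)$ is a reduced point. If $M$ has a flag of type $w$, then $v_{>k}\le w_{>k}$ for all $k$, and $p(w)\le p(v)$. If moreover $w$ is standard and $p(w)=p(v)$, then $\operatorname{rk}w_k=\operatorname{rk}v_k$ for all $k$.*

*Proof.* Every flag satisfies $R^k\subset F^k$, and this also holds for flags over a base scheme. This gives $v_{>k}\le w_{>k}$. If $w=v$, the surjection $F/R^k\to F/F^k$ is a map of flat families of the same class, hence an isomorphism. So $\mathrm{Fl}_v(M)$ is a reduced point.

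At the generic point of $X$, the field $\theta$ is a nilpotent matrix whose centralizer has dimension $p(v)$. The flag defines a parabolic subalgebra $\mathfrak p$ whose nilradical $\mathfrak n$ contains $\theta$. Since $[\theta,\mathfrak p]\subset\mathfrak n$, the centralizer has dimension at least $\dim\mathfrak p/\mathfrak n=p(w)$.

If $w$ is standard, both rank sequences are partitions, and that of $v$ dominates that of $w$. The sum of squares is strictly increasing for dominance. ∎

**Lemma 2.2.** *If $v$ is standard and $\operatorname{rk}v_k>\operatorname{rk}v_{k+1}$, then $F/R^k$ is torsion-free for some $M\in S_v$.*

*Proof.* Put $u_j=\tau^{j-1}v_j$ and $\eta_j=u_j-u_{j+1}\ge0$. For $j>k$ choose a sheaf $A_j$ of class $\eta_j$ as follows: a vector bundle if $\operatorname{rk}\eta_j>0$, and the structure sheaf of a reduced divisor otherwise. Take these divisors disjoint. For $j>k$ put $B_j=\bigoplus_{i\ge j}A_i$. Then $B_{k+1}=V\oplus\mathcal O_D$, with $V$ locally free and $D$ reduced.

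Since $\operatorname{rk}u_k>\operatorname{rk}V$, there is a nonzero vector bundle $W_1$ of class $u_k-[V]$. Choose a surjection $W_1\to\mathcal O_D$. Choose bundles $W_1\subset\dots\subset W_k$ with $[W_{j+1}/W_j]=\tau^j\eta_{k-j}$. To do so, add a direct summand when this class has positive rank, and make a modification away from $D$ otherwise. The surjection then extends to $W_k$. With $B_j=V\oplus W_j$ for $j\le k$, we obtain a chain
$$B_1\hookrightarrow\dots\hookrightarrow B_k\to B_{k+1}\twoheadrightarrow B_{k+2}\twoheadrightarrow\cdots$$
in which $B_1\to B_{k+1}$ is surjective.

Put $G_j=B_j\otimes K^{1-j}$. The chain defines a nilpotent Higgs field on $F=\bigoplus_jG_j$. For $i\ge k$ we have $R^i=\bigoplus_{j>i}G_j$. Hence $F/R^k$ is torsion-free, and $[R^{j-1}/R^j]=v_j$ for $j>k$.

For $i\le k$ we have $R^i/R^k\cong\bigoplus_{j\le k-i}G_j\otimes K^{-i}$. So for $1\le i\le k$,
$$\tau^{i-1}[R^{i-1}/R^i]=[G_1]+\sum_{j=1}^{k-i}\big([G_{j+1}]-\tau^{-1}[G_j]\big)=u_k+\sum_{j=1}^{k-i}\eta_{k-j}=u_i .$$
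The Jordan type is therefore $v$. ∎

We will also use the following observation.

**(F)** *For fixed $\alpha$ and $C$, only finitely many standard words of class $\alpha$ have all their letters of positive rank of degree at least $-C$.*

Indeed, at most $\operatorname{rk}\alpha$ letters have positive rank, the other nonzero letters have positive degree, and the total degree is fixed.

## 3. Characteristic cycles

### 3.1. Recollections

The following facts are standard; see [KS, Ch. IX], [G], [Sch]. On a smooth variety $U$, the characteristic cycle map $CC$ is an isomorphism from constructible functions onto conic Lagrangian cycles in $T^*U$. We normalize it on Euler obstructions by $CC(\mathrm{Eu}_T)=(-1)^{\operatorname{codim}T}[T_T^*U]$. It then commutes with smooth pullback.

For a holomorphic germ $h$ at $u$, put
$$\operatorname{van}_hf(u)=f(u)-\int_{\text{Milnor fibre of }h\text{ at }u}f\,d\chi .$$
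This operation commutes with proper pushforward.

Suppose $CC(f)$ is supported on a closed conic Lagrangian subvariety $\Lambda'$. Let $z=(u,\xi)$ be a smooth point of $\Lambda'$, lying on the component $Z$. Choose $h$ so that the graph of $dh$ meets $Z$ transversally at $z$. Then
$$\operatorname{mult}_ZCC(f)=(-1)^{\dim U}\operatorname{van}_hf(u).\tag{2}$$

Let $\pi:Y\to U$ be proper, with $Y$ smooth and equidimensional. Let $L\subset Y\times_UT^*U$ be the subscheme defined by $\xi\circ d\pi=0$, and let $\kappa:L\to T^*U$ be the projection. Then $CC(\pi_*1_Y)$ is supported on $\kappa(L)$.

**Lemma 3.1.** *Suppose $\kappa(L)\subset\Lambda'$, and let $z\in Z$ be as above. Assume that the scheme $L_z=\kappa^{-1}(z)$ is smooth of pure dimension $e$. Assume also that through each point of $L_z$ there passes a local analytic section of $\kappa$ over $Z$. Then*
$$\operatorname{mult}_ZCC(\pi_*1_Y)=(-1)^{\dim Y-\dim U-e}\chi(L_z).$$

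*Proof.* Fix $y\in L_z$ and local coordinates on $Y$ and $U$. Let $A=d\pi_y$, and let $B$ be the Hessian of $\xi\cdot\pi$ at $y$. Then
$$T_yL=\{(\dot y,\dot\xi):B\dot y+A^t\dot\xi=0\},\qquad d\kappa(\dot y,\dot\xi)=(A\dot y,\dot\xi).$$
Since $B$ is symmetric, $d\kappa(T_yL)$ is isotropic. The local section shows that it contains the Lagrangian subspace $T_zZ$. So it equals $T_zZ$.

Choose $h$ as in (2), and let $\Gamma$ be the graph of $dh$. The critical scheme of $h\circ\pi$ is $\kappa^{-1}(\Gamma)$. As $T_z\Gamma\cap T_zZ=0$, its tangent space at $y$ is $\ker d\kappa=T_yL_z$. It contains the smooth scheme $L_z$, so it equals $L_z$ near $y$.

By the Morse–Bott lemma, $h\circ\pi$ is locally a constant plus a sum of $\dim Y-e$ squares. Hence $\operatorname{van}_{h\circ\pi}1_Y(y)=(-1)^{\dim Y-e}$. At the other points of $\pi^{-1}(u)$ the function $h\circ\pi$ is a submersion, so $\operatorname{van}_{h\circ\pi}1_Y$ vanishes there. Integrate over $\pi^{-1}(u)$ and apply (2). ∎

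### 3.2. Monomials on the zero section

A *chart* is a smooth map $U\to\mathrm{Coh}_\alpha$ from a connected variety. The pullback $\Lambda_U$ of $\Lambda_\alpha$ is a closed conic Lagrangian subset of $T^*U$.

By compatibility with smooth pullback, there is a unique function $f_v\in\mathcal N_\alpha$ with characteristic cycle $[Z_v]$. On each chart only finitely many $f_v$ are nonzero. Every $f\in\mathcal N_\alpha$ has an expansion
$$f=\sum_v\mu_v(f)f_v,\tag{3}$$
where $\mu_v(f)$ is the multiplicity of $Z_v$ in $CC(f)$. The map $(\mu_v)_v:\mathcal N_\alpha\to\prod_v\mathbb Z$ is a topological isomorphism.

Let $\bar m_w$ be the restriction of $m_w$ to $\theta=0$. On a chart, $\bar m_w=\pi_*1_Y$, where $Y$ parametrizes a point $u\in U$ and a chain of subsheaves of $F_u$ with successive quotients of classes $w_k$. The stack of such chains is smooth, so $Y$ is smooth, of dimension $\dim U+\sum_{i<j}\langle w_j,w_i\rangle$.

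We use the standard description of $L$ in this situation, which goes back to Laumon. As a scheme,
$$L=\{(u,\theta,F^\bullet):F^\bullet\in\mathrm{Fl}_w(F_u,\theta)\}.\tag{4}$$
Indeed, $\operatorname{coker}d\pi$ is the cokernel of $\operatorname{Ext}^1_{\rm fil}(F,F)\to\operatorname{Ext}^1(F,F)$, where the source is the filtration-preserving Ext. These are top Ext sheaves, so they commute with base change. Serre duality in families identifies the linear forms on the cokernel with the $\theta$ satisfying $\theta F^{k-1}\subset F^k\otimes K$ for all $k$.

**Proposition 3.2.** *We have $\bar m_w\in\mathcal N_\alpha$. If $\mu_v(\bar m_w)\ne0$, then every $M\in S_v$ has a flag of type $w$. Moreover $\mu_v(\bar m_v)=\pm1$.*

*Proof.* The first two claims follow from (4). For the last, the sheaves $F/R^k$ have constant class over the reduced stack $S_v$, so they form flat families. Thus $R^\bullet$ defines a section of $\kappa$ over $S_v$. The fibres over $S_v$ are reduced points by Lemma 2.1. Apply Lemma 3.1 at a general point. ∎

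### 3.3. Products of two generators

Let $\chi_\eta(\gamma)$ be the generic value of $H\mapsto\chi(\mathrm{Gr}_\gamma H)$ on $\mathrm{Coh}_\eta$. Call $\delta\ge0$ *admissible for $\alpha$* if $\eta=\alpha-\delta-\tau\delta\ge0$. Equivalently, $(\alpha-\delta,\delta)$ is standard. For such $\delta$ put
$$\psi^\alpha_\delta(\gamma)=\chi_{\alpha-\delta-\tau\delta}(\gamma-\delta).$$
From the definition,
$$\psi^\alpha_\delta(\gamma)=0\ \text{ unless }\ \delta\le\gamma\le\alpha-\tau\delta,\qquad\psi^\alpha_\delta(\delta)=\psi^\alpha_\delta(\alpha-\tau\delta)=1.\tag{5}$$

A product of two generators vanishes where $\theta^2\ne0$. If $M\in S_{(\alpha-\delta,\delta)}$, the sheaf $H(M)=\ker\theta/R^1$ has class $\eta$. A two-step flag in $M$ is a subsheaf between $R^1$ and $\ker\theta$. So, as schemes,
$$\mathrm{Fl}_{(\alpha-\gamma,\gamma)}(M)=\mathrm{Gr}_{\gamma-\delta}(H(M)).\tag{6}$$

**Proposition 3.3.** *For every sheaf $F$ of class $\alpha$ and every $\gamma$,*
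$$\chi(\mathrm{Gr}_\gamma F)=\sum_{\delta\text{ admissible}}(-1)^{\langle\delta,\alpha-\delta\rangle}\,\psi^\alpha_\delta(\gamma)\,f_{(\alpha-\delta,\delta)}(F).$$

*Proof.* Both sides vanish unless $0\le\gamma\le\alpha$. In that case put $\beta=\alpha-\gamma$, so that the left side is $\bar m_{(\beta,\gamma)}(F)$. By Proposition 3.2, only words $v=(\alpha-\delta,\delta)$ occur in its expansion (3).

Over $S_v$ the sheaves $F/R^1$ and $F/\ker\theta\cong R^1\otimes K$ are flat, so $M\mapsto H(M)$ is a morphism $S_v\to\mathrm{Coh}_\eta$. It is surjective: take the direct sum of $(H,0)$ and $(J\otimes K)\oplus J$, where $[J]=\delta$ and the Higgs field is the identity of $J\otimes K$.

The stack of pairs $G\subset H$ with $[G]=\gamma-\delta$ is smooth, and it is proper and representable over $\mathrm{Coh}_\eta$. By generic smoothness, this map is smooth over a dense open substack. Its fibres there are empty or of pure dimension
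$$e=\langle\gamma-\delta,\beta-\tau\delta\rangle.$$
Pull this family back to the irreducible stack $S_v$. By (4) and (6), both hypotheses of Lemma 3.1 hold at a general point of $S_v$. Hence
$$\mu_v(\bar m_{(\beta,\gamma)})=(-1)^{\langle\gamma,\beta\rangle-e}\,\psi^\alpha_\delta(\gamma).$$
Finally, (1) gives
$$\langle\gamma,\beta\rangle-e=\langle\delta,\beta\rangle-\langle\delta,\gamma\rangle+\langle\delta,\delta\rangle\equiv\langle\delta,\alpha-\delta\rangle\pmod2.\qquad∎$$

The sign does not depend on $\gamma$, which gives the next statement.

**Corollary 3.4.** *Let $\Omega\subset\Lambda_\alpha$ be bounded and open. There are finitely many admissible classes $\delta$ and constructible functions $c_\delta:\Omega\to\mathbb Z$ such that*
$$m_{(\alpha-\gamma,\gamma)}(M)=\sum_\delta c_\delta(M)\,\psi^\alpha_\delta(\gamma)\qquad\text{for all }M\in\Omega,\ 0\le\gamma\le\alpha .$$

*Proof.* Where $\theta^2\ne0$, take $c_\delta=0$. The rest of $\Omega$ is a finite union of strata $\Omega\cap S_{(\alpha-\varepsilon,\varepsilon)}$. On such a stratum, $H(M)$ runs through a bounded family of class $\eta=\alpha-\varepsilon-\tau\varepsilon$. Use (6) and apply Proposition 3.3 to $H(M)$. Only finitely many terms occur, and $\psi^\eta_\delta(\gamma-\varepsilon)=\psi^\alpha_{\delta+\varepsilon}(\gamma)$. ∎

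## 4. Proofs of Theorems A and B

Fix $\alpha$, of rank $r$. Let $\Phi$ be the group of linear forms on $\mathcal H^0_\alpha$ generated by the evaluations $\mathrm{ev}_M:f\mapsto f(M)$. For a bounded open $\Omega$, let $\Phi_\Omega$ be the subgroup generated by the $\mathrm{ev}_M$ with $M\in\Omega$. Thus $\Phi=\bigcup_\Omega\Phi_\Omega$.

We write $\varphi(w)$ for $\varphi(m_w)$. For $\varphi\neq0$, put $p(\varphi)=\max\{p(w):\varphi(w)\ne0\}$.

**Lemma 4.1 (exchange).** *Let $\varphi\in\Phi$ be nonzero on a word with adjacent letters $(\beta,\gamma)$. Then there is $\delta\ge0$, with $\delta\le\gamma$ and $\tau\delta\le\beta$, such that $\varphi$ remains nonzero after either of the replacements*
$$\text{(I)}\quad(\beta,\gamma)\mapsto(\beta+\gamma-\delta,\ \delta),\qquad\qquad\text{(II)}\quad(\beta,\gamma)\mapsto(\tau\delta,\ \beta+\gamma-\tau\delta).$$

*Proof.* Put $\sigma=\beta+\gamma$. Keep the other letters fixed and consider
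$$\psi(\gamma')=\varphi(\dots,\sigma-\gamma',\gamma',\dots),\qquad0\le\gamma'\le\sigma .$$
We claim that $\psi$ is a finite sum $\sum_\varepsilon c_\varepsilon\psi^\sigma_\varepsilon$. It suffices to treat $\varphi=\mathrm{ev}_M$. Omit the step of the flag lying between the two letters. The remaining data form a projective scheme that does not depend on $\gamma'$. It carries a bounded family of nilpotent Higgs subquotients of class $\sigma$, and $\psi(\gamma')$ is the integral of $m_{(\sigma-\gamma',\gamma')}$ over this family. Integrating Corollary 3.4 proves the claim.

Let $\delta$ be the least class with $c_\delta\ne0$. By (5), $\psi$ vanishes outside the interval $[\delta,\sigma-\tau\delta]$ and equals $c_\delta$ at both endpoints. This interval contains $\gamma$, because $\psi(\gamma)\ne0$. ∎

**Lemma 4.2.** *For each bounded open $\Omega$ there is a finite set $\Sigma_\Omega$ of standard words with the following property. For every nonzero $\varphi\in\Phi_\Omega$, the set*
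$$\{v\text{ standard}:\ \varphi(v)\ne0,\ p(v)=p(\varphi)\}$$
*is nonempty and contained in $\Sigma_\Omega$. In particular, $\Phi_\Omega$ is finitely generated.*

*Proof.* Choose $N\ge0$ such that every quotient of a sheaf occurring in $\Omega$ has degree at least $-N$. Then $\varphi(w)\ne0$ implies $\deg w_1\ge-N$.

Let $T$ be the set of words of length $s$, zero letters allowed, with $\varphi(w)\ne0$ and $p(w)=p(\varphi)$. Here $s$ is any length for which $T$ is nonempty.

Apply Lemma 4.1 to a word of $T$, at two adjacent letters of ranks $a,b$. The new ranks are $c=\operatorname{rk}\delta\le\min(a,b)$ and $a+b-c$. If $c<\min(a,b)$, then $p$ increases, which is impossible. So
$$\operatorname{rk}\delta=\min(a,b),\quad\text{and both new words lie in }T.\tag{7}$$
In particular, (I) sorts two adjacent ranks into decreasing order. The subset $T^+\subset T$ of words with weakly decreasing ranks is therefore nonempty.

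Let $w\in T^+$, and let $w_k$ have rank $a>0$. Apply (II) successively at positions $(k-1,k),(k-2,k-1),\dots,(1,2)$. By (7), each step moves a letter of rank $a$ one place to the left, and its new degree is at most its old degree plus $\ell a$. We reach a word of $T$ whose first letter has degree at most $\deg w_k+(k-1)\ell a$. Since $ka\le r$, this gives
$$\deg w_k\ge-N-|\ell|r.\tag{8}$$
Let $\Sigma_\Omega$ be the set of standard words whose letters of positive rank satisfy (8). It is finite by (F), and it contains every standard word of $T$, for every $s$.

The bound (8) also shows that $T^+$ is finite. Choose $w\in T^+$ minimizing $\sum_k\deg w_{>k}$. Suppose that $w_k<\tau w_{k+1}$ for some $k$. Then these two letters have the same rank, and Lemma 4.1 gives $\tau\delta\le w_k<\tau w_{k+1}$. By (7), replacement (I) stays in $T^+$. It lowers $\deg w_{>k}$ and fixes the other $w_{>j}$, a contradiction. So $w$ is standard.

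It follows that $\Phi_\Omega\to\mathbb Z^{\Sigma_\Omega}$ is injective, so $\Phi_\Omega$ is finitely generated. ∎

**Proposition 4.3.** *Let $(\varphi_v)$ be a family in $\Phi$ indexed by the standard words of class $\alpha$. Suppose that $\varphi_v(v)=\pm1$, and that $\varphi_v(w)=0$ unless every $M\in S_v$ has a flag of type $w$. Then $(\varphi_v)$ is a $\mathbb Z$-basis of $\Phi$.*

*Proof.* By Lemma 2.1, $\varphi_v(w)\ne0$ implies $v_{>k}\le w_{>k}$ for all $k$. Hence, for every finite set $I$ of standard words, suitably ordered,
$$(\varphi_v(w))_{v,w\in I}\ \text{ is triangular with diagonal entries }\pm1.\tag{9}$$
This proves linear independence. Spanning does not follow from (9), since the order has infinite chains. We need a finer order.

For standard words, write $v\preceq w$ if the following hold:

- $\operatorname{rk}v_k=\operatorname{rk}w_k$ and $v_{>k}\le w_{>k}$ for all $k$;
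- $v_{>k}=w_{>k}$ whenever $\operatorname{rk}v_k>\operatorname{rk}v_{k+1}$.

This is a partial order.

*Step 1: if $w$ is standard, $\varphi_v(w)\ne0$ and $p(w)=p(v)$, then $v\preceq w$.* The first condition is Lemma 2.1. For the second, take $M$ as in Lemma 2.2. By hypothesis it has a flag of type $w$. Then $F^k/R^k$ is a subsheaf of rank zero of the torsion-free sheaf $F/R^k$, so it vanishes.

*Step 2: the set $\{w:v\preceq w\}$ is finite.* Suppose $\operatorname{rk}v_k>0$, and let $j\ge k$ be the last index with the same rank. Then $w_{>j}=v_{>j}$ and $w_{>j-1}\ge v_{>j-1}$, so $w_j\ge v_j$. Since $w$ is standard, $w_k\ge\tau^{j-k}v_j$. These two classes have equal rank, so $\deg w_k$ is bounded below. Apply (F).

*Step 3.* Let $W_n$ be the set of standard words with $p(w)=n$. By Steps 1 and 2, we may invert finite triangular matrices to obtain:

$(*)$ *Every finitely supported function $W_n\to\mathbb Z$ is the restriction of a finite integer combination of the $\varphi_v$ with $v\in W_n$.*

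Now let $0\ne\varphi\in\Phi$ and $n=p(\varphi)$. By Lemma 4.2, $\varphi|_{W_n}$ has finite support. Choose a combination $\varphi'$ as in $(*)$ that agrees with $\varphi$ on $W_n$. By Lemma 2.1, $\varphi'$ vanishes on all words with $p(w)>n$. So $\varphi-\varphi'$ vanishes on these words and on $W_n$. By Lemma 4.2, either $\varphi=\varphi'$ or $p(\varphi-\varphi')<n$. Induction on $n$ finishes the proof. ∎

**Proof of Theorems A and B.** Two families satisfy the hypotheses of Proposition 4.3.

The first is $\varphi_v=\rho_v$. There are countably many words and $\mathbb C$ is uncountable, so $\rho_v=\mathrm{ev}_M$ on $\mathcal H^0_\alpha$ for a very general $M\in S_v$. Thus $\rho_v\in\Phi$. We have $\rho_v(v)=1$ by Lemma 2.1. The vanishing hypothesis holds because admitting a flag is a closed condition.

The second is $\varphi_v(f)=\mu_v(f|_{\theta=0})$. By Proposition 3.2, we need only check that this lies in $\Phi$. Choose a chart $U$ over which $Z_v$ is nonempty, and let $T^*_{T_1}U,\dots,T^*_{T_n}U$ be the components of $\Lambda_U$. On $U$, every function of $\mathcal N_\alpha$ is an integer combination of the $\mathrm{Eu}_{T_i}$. The matrix of values of the $\mathrm{Eu}_{T_i}$ at general points of the $T_j$ is unitriangular. So $\mu_v$ is an integer combination of evaluations at these points.

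Since $\mathcal N_\alpha$ is closed, restriction sends $\mathcal H_\alpha$ into $\mathcal N_\alpha$. For either family we therefore have a continuous map
$$\iota=(\varphi_v)_v:\ \mathcal H_\alpha\to\prod_v\mathbb Z .$$
Its image is dense, by (9).

Let $\Omega$ be bounded and open. By Lemma 4.2 and Proposition 4.3, $\Phi_\Omega$ lies in the span of finitely many $\varphi_v$, say those with $v\in I$. The resulting expressions for the $\mathrm{ev}_M$, $M\in\Omega$, hold on $\mathcal H_\alpha$ by continuity. Hence
$$\varphi_v(f)=0\text{ for all }v\in I\quad\Longrightarrow\quad f|_\Omega=0 .$$
So $\iota$ is injective and a homeomorphism onto its image. As $\mathcal H_\alpha$ is complete, the image is closed. Thus $\iota$ is a topological isomorphism.

The first family gives Theorem A. The second, together with (3), shows that restriction $\mathcal H_\alpha\to\mathcal N_\alpha$ is a topological isomorphism. Restriction is multiplicative, because every subsheaf of $F$ is a Higgs subsheaf of $(F,0)$. This proves Theorem B. ∎

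## 5. The presentation in positive genus

From now on $g\ge1$.

### 5.1. A duality for Quot schemes

The next result is an Euler characteristic form of the functional equation of Eisenstein series. Its proof by slope truncation is modelled on Bridgeland's treatment of stable pairs [Br].

**Proposition 5.1.** *For every vector bundle $V$ on $X$ and all $k,d$,*
$$\chi(\mathrm{Gr}_{(k,d)}V)=\chi(\mathrm{Gr}_{(k,-d-k\ell)}V^*).$$
*In particular, $\chi(\mathrm{Gr}_\gamma V)=0$ for all but finitely many $\gamma$.*

*Proof.* We may assume $V\ne0$. Let $P(Y)\in\mathbb Q(t)$ be the virtual Poincaré function of a finite type stack with affine stabilizers [J]. We normalize it so that $P(\mathbb A^1)=t^2$, and so that $P(Y)|_{t=1}=\chi(Y)$ for schemes. The stack of extensions of a fixed sheaf $G''$ by a fixed sheaf $G'$ contributes $t^{-2\langle G'',G'\rangle}$.

We use Zagier's solution of the Harder–Narasimhan recursion ([Z]; see [MR, §2] for the motivic form). It expresses $P$ of the stack of semistable bundles of rank $n>0$ and any fixed degree as a sum over compositions $n=n_1+\dots+n_s$. Up to a sign and a power of $t$, the summand is
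$$\frac{P_{n_1}\cdots P_{n_s}}{\prod_{i<s}(1-t^{2(n_i+n_{i+1})})},\qquad P_m=\frac{(1-t)^{2g}}{t^2-1}\prod_{i=1}^{m-1}\frac{(1-t^{2i+1})^{2g}}{(1-t^{2i})(1-t^{2i+2})}.$$
At $t=1$, the function $P_m$ vanishes to order $2g-1+(m-1)(2g-2)\ge1$. The denominator of the summand vanishes to order $s-1$. So every summand vanishes at $t=1$. For a Harder–Narasimhan stratum, $P$ is a power of $t$ times a product of such semistable contributions. Hence:

$(**)$ *For any finite union of Harder–Narasimhan strata of nonzero bundles, $P$ is regular and vanishes at $t=1$.*

Let $\mu_{\min},\mu_{\max}$ denote the extreme Harder–Narasimhan slopes. Put $a=\mu_{\min}(V)-\ell$ and $b=\mu_{\max}(V)$. Let $\mathcal B^{\le b}_\gamma$, $\mathcal B^{<a}_\gamma$ and $\mathcal B^{[a,b]}_\gamma$ be the stacks of bundles of class $\gamma$ with all Harder–Narasimhan slopes in the indicated range. They are finite unions of strata. For such a stack $\mathcal B$, put
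$$I_V(\mathcal B)=\sum_nt^{2n}P\big(\{G\in\mathcal B:\dim\operatorname{Hom}(G,V)=n\}\big).$$
This is $P$ of the stack of pairs $(G,\ G\to V)$ with $G\in\mathcal B$. We compute $I_V(\mathcal B^{\le b}_\gamma)$ in two ways.

First, stratify by the class $\gamma'$ of the image of $G\to V$. The image has slopes at most $b$, so $G$ has slopes at most $b$ if and only if the kernel does. Therefore
$$I_V(\mathcal B_\gamma^{\le b})=\sum_{\gamma'}P(\mathrm{Gr}_{\gamma'}V)\,P(\mathcal B^{\le b}_{\gamma-\gamma'})\,t^{-2\langle\gamma',\gamma-\gamma'\rangle}.$$
This sum is finite. By $(**)$ it is regular at $t=1$, with value $\chi(\mathrm{Gr}_\gamma V)$.

Second, let $G'\subset G$ be the part of the Harder–Narasimhan filtration with slopes at least $a$, and let $G''=G/G'$. Then $\operatorname{Ext}^1(G'',V)=\operatorname{Hom}(V,G''\otimes K)^*=0$. So $\dim\operatorname{Hom}(G,V)=\dim\operatorname{Hom}(G',V)+\langle G'',V\rangle$, and
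$$I_V(\mathcal B_\gamma^{\le b})=\sum_{\gamma'}I_V(\mathcal B^{[a,b]}_{\gamma'})\,P(\mathcal B^{<a}_{\gamma-\gamma'})\,t^{2\langle\gamma-\gamma',[V]-\gamma'\rangle}.$$
This sum is also finite, and its nonzero terms with $\gamma'\ne\gamma$ have $\operatorname{rk}\gamma'<\operatorname{rk}\gamma$. By $(**)$ and induction on the rank,
$$I_V(\mathcal B^{[a,b]}_\gamma)\ \text{ is regular at }t=1,\text{ with value }\chi(\mathrm{Gr}_\gamma V).\tag{10}$$

The interval attached to $V^*$ is $[-b-\ell,-a-\ell]$. The map $G\mapsto G^*\otimes K^{-1}$ is an isomorphism from $\mathcal B^{[a,b]}_{(k,d)}$ onto $\mathcal B^{[-b-\ell,-a-\ell]}_{(k,-d-k\ell)}$. By Serre duality,
$$\dim\operatorname{Hom}(G^*\otimes K^{-1},V^*)=\dim\operatorname{Hom}(G,V)-\langle G,V\rangle .$$
So $I_V$ of the first stack and $I_{V^*}$ of the second differ by a power of $t$. Now apply (10) to $V$ and to $V^*$.

The last assertion follows because the degrees of subsheaves of $V$ and of $V^*$ are bounded above. ∎

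For a sheaf $H$ of rank $i+j$ and degree $h$, put
$$Q_{i,j}(H;x,y)=\sum_d\chi(\mathrm{Gr}_{(j,d)}H)\,x^{h-d}y^d .$$

**Corollary 5.2.** *The series $Q_{i,j}(H;x,y)$ is a Laurent polynomial, and*
$$(1-y/x)^{i\ell}\,Q_{i,j}(H;x,y)=(1-x/y)^{j\ell}\,Q_{j,i}(H;y,x).$$

*Proof.* Write $H=V\oplus T$, with $V$ locally free and $T$ torsion. Taking fixed points of the $\mathbb C^*$-action that scales $T$ gives $Q_{i,j}(H)=Q_{i,j}(V)Q_{0,0}(T)$. The polynomial $Q_{0,0}(T)$ is symmetric in $x,y$, because $T\cong\mathcal Ext^1(T,\mathcal O_X)$ and this duality exchanges subsheaves and quotients. So we may assume $H=V$.

Put
$$A=\sum_d\chi\big(\{\text{locally free quotients of }V\text{ of class }(j,d)\}\big)\,x^{h-d}y^d\ \in\ x^h\,\mathbb Z((y/x)).$$
For any bundle of rank $k$, the Euler characteristics of its Quot schemes of finite length quotients have generating series $(1-z)^{-k\chi(X)}=(1-z)^{k\ell}$; see [R]. Sorting subsheaves of $V$ by their saturation gives
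$$Q_{j,i}(V;y,x)=(1-y/x)^{i\ell}A.$$
The subbundles of rank $j$ of $V^*$ are the duals of the quotients counted by $A$. So the same argument gives
$$\sum_d\chi(\mathrm{Gr}_{(j,-d)}V^*)\,x^{h-d}y^d=(1-y/x)^{j\ell}A .$$
By Proposition 5.1, and because $\ell$ is even,
$$Q_{i,j}(V;x,y)=(x/y)^{j\ell}(1-y/x)^{j\ell}A=(1-x/y)^{j\ell}A .$$
The identity follows. Polynomiality is the last assertion of Proposition 5.1. ∎

### 5.2. Proof of Theorem C

*The relations hold.* Evaluate both sides of (R) at $M$ of rank $a+b$. Both vanish unless $\theta^2=0$ and $[R^1]=(c,n)$ with $c\le b$. In that case (6) gives, with $H=H(M)$,
$$\big(E_a(x)E_b(y)\big)(M)=(xy)^nx^{c\ell}\,Q_{a-c,b-c}(H;x,y),$$
$$\big(E_b(y)E_a(x)\big)(M)=(xy)^ny^{c\ell}\,Q_{b-c,a-c}(H;y,x).$$
By Corollary 5.2, the second Laurent polynomial equals the first multiplied by
$$\Big(\frac yx\Big)^{c\ell}\frac{(1-y/x)^{(a-c)\ell}}{(1-x/y)^{(b-c)\ell}}=\Big(\frac yx\Big)^{b\ell}\Big(1-\frac yx\Big)^{(a-b)\ell}.$$
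This is (R).

*The relations are complete.* In coefficients, (R) reads
$$e_{(b,n)}e_{(a,m)}=\sum_{j=0}^{(a-b)\ell}(-1)^j\binom{(a-b)\ell}{j}\,e_{(a,\,m+b\ell+j)}\,e_{(b,\,n-b\ell-j)} .$$
The relations with $a>b$ express each monomial as a finite combination of monomials $m_w$ with weakly decreasing ranks. Within a block of letters of equal rank $a$, the relation with $a=b$ transposes two adjacent numbers $\deg w_k+ka\ell$. Sorting these numbers into weakly decreasing order in each block produces a standard word.

So the standard monomials span the ring defined by (R). Their images in $\mathcal H^0$ are linearly independent by (9). This proves the presentation and the basis statement.

*The standard monomials are locally finite.* Let $\Omega$ and $N$ be as in Lemma 4.2. Suppose $w$ is standard and $m_w(M)\ne0$ for some $M\in\Omega$. Let $w_k$ have rank $b>0$.

If $k>1$, put $a=\operatorname{rk}w_{k-1}\ge b$. Replace $e_{w_{k-1}}e_{w_k}$ by $E_a(x)E_b(y)$ in $m_w$, and evaluate at $M$. The resulting series is nonzero. It is a Laurent polynomial: as in Lemma 4.1, its coefficients are given by a finite combination of functions $\psi^\sigma_\varepsilon$, and these have finite support by Corollary 5.2 applied to a very general sheaf.

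Let $n_0\le\deg w_k$ be its lowest exponent of $y$. By (R), we still get a nonzero value at $M$ when the two letters are replaced by $(b,n_0+b\ell)$ followed by the complementary letter of rank $a$. Repeating this moves a letter of rank $b$ to the first position, with degree at most $\deg w_k+(k-1)b\ell$. Hence (8) holds for $w$. By (F), only finitely many standard monomials are nonzero on $\Omega$.

*The completion.* By local finiteness, $\varphi\mapsto(\varphi(m_v))_v$ maps $\Phi$ into $\bigoplus_v\mathbb Z$. This map is injective, because the $m_v$ span $\mathcal H^0_\alpha$. It is surjective by $(*)$ and induction on the largest value of $p$ on the support. Theorem A and Proposition 4.3 identify $\mathcal H_\alpha$ with $\operatorname{Hom}(\Phi,\mathbb Z)$. Therefore $\mathcal H_\alpha=\prod_v\mathbb Z\,m_v$. The coefficient functionals belong to $\Phi$, so they are continuous. ∎

**Corollary 5.3.** *Let $g\ge1$ and $n\ge1$. Even over $\mathbb Q$, the closed subalgebra generated by the $e_\alpha$ with $\operatorname{rk}\alpha\le n$ contains no function that is generically $1$ on the zero section of $\Lambda_{(n+1,d)}$ and generically $0$ on the other components.*

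*Proof.* By Theorem A, such a function must be $e_{(n+1,d)}$. The relations (R) preserve the multiset of positive ranks of a monomial. So elements of the subalgebra involve only standard monomials whose letters have rank at most $n$. The standard monomial $e_{(n+1,d)}$ is not of this form. ∎

## References

[B] T. Bozec, *Irreducible components of the global nilpotent cone*, with an appendix by A. Mellit, arXiv:1712.07362.

[Br] T. Bridgeland, *Hall algebras and curve-counting invariants*, J. Amer. Math. Soc. 24 (2011).

[G] V. Ginzburg, *Characteristic varieties and vanishing cycles*, Invent. Math. 84 (1986).

[GLS] C. Geiss, B. Leclerc, J. Schröer, *Semicanonical bases and preprojective algebras*, Ann. Sci. École Norm. Sup. 38 (2005).

[H] L. Hennecart, *Perverse sheaves with nilpotent singular support on the stack of coherent sheaves on an elliptic curve*, arXiv:2101.03813.

[J] D. Joyce, *Motivic invariants of Artin stacks and 'stack functions'*, Q. J. Math. 58 (2007).

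[KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.

[La1] G. Laumon, *Correspondance de Langlands géométrique pour les corps de fonctions*, Duke Math. J. 54 (1987).

[La2] G. Laumon, *Un analogue global du cône nilpotent*, Duke Math. J. 57 (1988).

[Lu] G. Lusztig, *Semicanonical bases arising from enveloping algebras*, Adv. Math. 151 (2000).

[MR] S. Mozgovoy, M. Reineke, *Moduli spaces of stable pairs and non-abelian zeta functions of curves via wall-crossing*, arXiv:1310.4991.

[MS] S. Mozgovoy, O. Schiffmann, *Counting Higgs bundles and type A quiver bundles*, Compos. Math. 156 (2020).

[NSS] A. Neguţ, F. Sala, O. Schiffmann, *Shuffle algebras for quivers as quantum groups*, Math. Ann. (2025).

[P] G. Pouchin, *Higgs algebra of curves and loop crystals*, arXiv:1005.3732.

[R] A. T. Ricolfi, *On the motive of the Quot scheme of finite quotients of a locally free sheaf*, arXiv:1907.08123.

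[S1] O. Schiffmann, *Lectures on canonical and crystal bases of Hall algebras*, arXiv:0910.4460.

[S2] O. Schiffmann, *Indecomposable vector bundles and stable Higgs bundles over smooth projective curves*, Ann. of Math. 183 (2016).

[Sch] J. Schürmann, *A general intersection formula for Lagrangian cycles*, Compos. Math. 140 (2004).

[SS] F. Sala, O. Schiffmann, *Cohomological Hall algebra of Higgs sheaves on a curve*, arXiv:1801.03482.

[Y] J. Yuan, *Eisenstein sheaves, Hall categories, and Canonical bases*, arXiv:2612.17021.

[Z] D. Zagier, *Elementary aspects of the Verlinde formula and of the Harder–Narasimhan–Atiyah–Bott formula*, Israel Math. Conf. Proc. 9 (1996).
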